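\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
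\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\Prop}{\mathrm{Prop}}
\newcommand{\SmProj}{\mathrm{SmProj}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\kgl}{\mathrm{kgl}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cl}{\mathrm{cl}}

\begin{document}

\title{Motivic spectra from proper schemes}
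\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over any noetherian base of finite dimension, the stable motivic homotopy category is freely generated by the cohomology of proper schemes, subject only to the K\"unneth formula, excision for abstract blowups, and invertibility of the reduced cohomology of $\PP^1$. Smooth schemes, Nisnevich descent and $\A^1$-invariance do not appear in this presentation, and no primes are inverted. Over a field of characteristic zero it follows that the category is obtained from smooth projective varieties by imposing the blowup relation and inverting $\PP^1$. This lifts Bittner's presentation of the Grothendieck ring of varieties to motivic homotopy theory.

The main step is a theorem about sheaf theories: in the presence of proper base change and localization, invertibility of the compactly supported cohomology of $\A^1$ implies smooth base change, Poincar\'e duality and homotopy invariance.

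Lastly, we describe resolvable motives over an affine Dedekind scheme in terms of smooth projective schemes alone, answering a question of Annala and Pstr\k{a}gowski.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Motivic homotopy theory starts from smooth schemes and imposes two relations by hand, Nisnevich descent and $\A^1$-invariance. Weight filtrations and motivic measures are built the other way round. They are first defined on proper schemes, where neither relation can be stated, and the relation which they visibly satisfy is the blowup formula. This difference is most serious at the characteristic, where de Rham and crystalline cohomology behave well on smooth projective varieties and fail to be $\A^1$-invariant on open ones. We show here that, once the projective line is inverted, the two starting points lead to the same theory.

That cohomology with compact supports is controlled by proper varieties and blowups is an old principle. It underlies the weight complex of Gillet--Soul\'e \cite{GS}, the extension criterion of Guill\'en--Navarro Aznar \cite{GN} and Bittner's presentation of the Grothendieck ring \cite{Bittner}. Kuijper has given it an $\infty$-categorical form, both for cohomology theories and for sheaf theories \cite{Kuijper1,Kuijper2}. These results supply functoriality for proper maps and open immersions. The known universal properties of the stable motivic homotopy category, due to Robalo \cite{Robalo} and Drew--Gallauer \cite{DG}, take as input the behaviour of smooth maps together with $\A^1$-invariance. Our contribution is to derive the second kind of structure from the first.

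\subsection{Statement of results}

Let $S$ be a noetherian scheme of finite Krull dimension, and let $\Prop_S$ be the category of proper $S$-schemes. An \emph{abstract blowup square} is a cartesian square
\begin{equation}\label{eq:square}
\begin{tikzcd}
Z' \arrow[r,hook]\arrow[d] & X'\arrow[d]\\
Z\arrow[r,hook] & X
\end{tikzcd}
\end{equation}
in which $Z\to X$ is a closed immersion and $X'\to X$ is proper and an isomorphism over $X-Z$. A functor from $\Prop_S^\op$ to a stable $\infty$-category is \emph{excisive} if it vanishes on $\emptyset$ and takes abstract blowup squares to cartesian squares. The basic example takes values in the Morel--Voevodsky category:
\[
h\colon \Prop_S^\op\to\SH_S,\qquad (\pi\colon X\to S)\mapsto\pi_*\one_X.
\]
It is symmetric monoidal, and the fibre of $h(\PP^1)\to h(\infty)$ is inverse to the Tate object $\T=(\PP^1,\infty)$. Our main result is that these properties characterize it.

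\begin{theorem}\label{thm:main}
Let $\Ec$ be a presentably symmetric monoidal stable $\infty$-category. Composition with $h$ is an equivalence between the spaces of
\begin{enumerate}
\item colimit-preserving symmetric monoidal functors $\SH_S\to\Ec$, and
\item symmetric monoidal excisive functors $H\colon\Prop_S^\op\to\Ec$ for which the fibre of $H(\PP^1)\to H(\infty)$ is invertible.
\end{enumerate}
\end{theorem}

There is a version for theories without a K\"unneth formula. Write $\Pc_S$ for the symmetric monoidal $\infty$-category of excisive presheaves of spectra on $\Prop_S$, so that $\Pc_S[\T^{-1}]$ is the $\infty$-category of $\PP^1$-stable cohomology theories on proper schemes.

\begin{corollary}\label{cor:dual}
There is a symmetric monoidal equivalence
\[
\Pc_S[\T^{-1}]\simeq\Ind\big((\SH_S^\omega)^\op\big)=\Fun^{\mathrm{ex}}(\SH_S^\omega,\Sp)
\]
which takes the object represented by $X\in\Prop_S$ to $h(X)$.
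\end{corollary}

For affine $S$, let $\SmProj_S$ be the category of smooth projective $S$-schemes. Let $\Pc_S^\sm$ consist of the presheaves of spectra on $\SmProj_S$ which vanish on $\emptyset$ and take blowup squares with $S$-smooth centre to cartesian squares, and put
\[
\Mc_S:=\Pc^\sm_S[\T^{-1}].
\]

\begin{theorem}\label{thm:bittner}
If $k$ is a field of characteristic zero, then $X\mapsto\Sigma^\infty_\T X_+$ extends to a symmetric monoidal equivalence $\Mc_k\simeq\SH_k$.
\end{theorem}

We deduce these results from a statement about sheaf theories. By a \emph{proper formalism} we mean a system of stable $\infty$-categories $\Dc(X)$ which satisfies localization, and in which proper pushforward and extension by zero satisfy base change and the projection formula (Definition~\ref{def:formalism}). This is what one needs in order to define $f_!$. Nothing is assumed about smooth or \'etale maps other than open immersions.

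\begin{theorem}\label{thm:duality}
Let $\Dc$ be a proper formalism over $S$, let $p\colon\A^1_S\to S$ be the projection, and suppose that $p_!\one$ is invertible. Then:
\begin{enumerate}
\item for every smooth morphism $f$, the functor $f^*$ has a left adjoint $f_\sharp$, which satisfies base change and the projection formula;
\item for every $X$, the functor $p^*\colon\Dc(X)\to\Dc(\A^1_X)$ is fully faithful;
\item for every $X$, the functor $p_\sharp s_*$ is an autoequivalence of $\Dc(X)$, where $s$ is the zero section.
\end{enumerate}
Moreover, every morphism of proper formalisms out of $\Dc$ commutes with the functors $f_\sharp$.
\end{theorem}

Thus $\Dc$ satisfies the axioms of Voevodsky and Ayoub, and so it has Poincar\'e duality for all smooth separated morphisms \cite{Ayoub,CD}. The closest earlier results are the duality theorems of Zavyalov \cite{Zavyalov} and Kipp \cite{Kipp}. Both assume that \'etale morphisms are cohomologically \'etale, and both use additional structure, such as first Chern classes. Neither is available in the universal example to which we apply Theorem~\ref{thm:duality}.

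Our last result concerns weights. Over an affine Dedekind scheme, Annala and Pstr\k{a}gowski \cite{AP} construct weight filtrations, without inverting residue characteristics, on the category $\DM^\kgl_{S,\res}$ of \emph{resolvable motives}. This is the thick subcategory of $\Mod_\kgl(\SH_S)$ generated by the Tate twists of smooth projective schemes. In \cite[\S4.3]{AP} they ask for a description of this category which uses only projective geometry. They conjecture that it can be obtained from presheaves on (log) smooth projective schemes by imposing conditions such as blowup excision, inverting suitable objects, and passing to $\kgl$-modules. We confirm this. No log structures are needed, and only $\T$ has to be inverted.

\begin{theorem}\label{thm:resolvable}
Let $S$ be affine, let $E\in\CAlg(\SH_S)$ be oriented, and let $E'\in\CAlg(\Mc_S)$ be its restriction to smooth projective schemes. Then the functor
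\[
\Mod_{E'}(\Mc_S)\to\Mod_E(\SH_S)
\]
is fully faithful. In particular, if $S$ is an affine Dedekind scheme, then
\[
\DM^\kgl_{S,\res}\simeq\Mod_{\kgl'}(\Mc_S)^\omega.
\]
\end{theorem}

\begin{remark}
Resolution of singularities enters only in Theorem~\ref{thm:bittner}, and we do not prove that theorem in positive characteristic. Over a perfect field it would imply that all compact $\kgl$-motives are resolvable, and with it a conjecture of Annala--Satriano--Sundbo \cite{ASS} which we leave open.
\end{remark}

\subsection{Notation and conventions}

Throughout, $S$ is noetherian of finite dimension and $\Sch_S$ is the category of $S$-schemes of finite type. We write $\map$ for mapping spectra, $(-)^\omega$ for compact objects, and $N/N'$ for the cofibre of a given map $N'\to N$. The notation $\Cc[x^{-1}]$ refers to formal inversion in presentably symmetric monoidal $\infty$-categories \cite[\S2.1]{Robalo}. Tate twists are $N(n):=N\otimes\T^{\otimes n}$.

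\section{Duality in proper formalisms}

This section contains the proof of Theorem~\ref{thm:duality}. We first construct a cycle class for the origin of $\A^1$. It gives duality for the affine line, and its pullbacks along equations give traces for \'etale maps.

\subsection{Proper formalisms}

\begin{definition}\label{def:formalism}
A \emph{proper formalism} over $S$ is a functor $\Dc\colon\Sch_S^\op\to\CAlg(\mathrm{Pr}^{\mathrm L}_{\mathrm{st}})$, written $f\mapsto f^*$, with the following properties.
\begin{itemize}
\item[(P)] If $f$ is proper, the right adjoint $f_*$ of $f^*$ satisfies base change and the projection formula.
\item[(O)] If $j$ is an open immersion, then $j^*$ has a left adjoint $j_!$, which satisfies base change and the projection formula.
\item[(L)] We have $\Dc(\emptyset)=0$. If $i$ is a closed immersion with open complement $j$, then $j_!j^*\to\id\to i_*i^*$ is a cofibre sequence.
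\end{itemize}
A \emph{morphism} of proper formalisms is a natural transformation $\Phi$ such that the exchange map $\Phi f_*\to f_*\Phi$ is an equivalence for every proper $f$.
\end{definition}

\begin{recollection}[Exceptional pushforward]\label{rec:shriek}
By base change, $i_*$ and $j_!$ are fully faithful. By (L), the pair $(i^*,j^*)$ is conservative and the kernel of $j^*$ is the image of $i_*$. It follows that proper pushforward commutes with extension by zero, as this can be tested after applying $i^*$ and $j^*$. Nagata compactification then extends $\Dc$ to a three-functor formalism \cite[Proposition~A.5.10]{Mann}, \cite[Lecture~IV]{Scholze}. That is, there are functors $f_!$ for separated $f$, equal to $f_*$ for proper maps and to $j_!$ for open immersions, which are coherently compatible with composition, base change and the projection formula.

By (L), a morphism of proper formalisms commutes with $j_!$. Hence it commutes with all $f_!$. It respects the base change and projection equivalences, because these are composites of the exchange maps in (P) and (O).
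\end{recollection}

\begin{notation}
For separated $f\colon X\to S$ we write $h_c(X):=f_!\one$. This is contravariant for proper maps and covariant for open immersions, and $h_c(X\times Y)\simeq h_c(X)\otimes h_c(Y)$. We put $\LL:=h_c(\A^1)$ and use the same letter for its pullbacks. We write $p\colon\A^1\to S$ for the projection and $s$ for the zero section.
\end{notation}

\begin{definition}
A morphism $f$ is \emph{admissible} if, for $f$ and each of its base changes, the pullback functor has a left adjoint $f_\sharp$ which satisfies base change and the projection formula.
\end{definition}

Admissible morphisms include open immersions, and they are closed under composition and base change. We will produce more of them from the following data.

\begin{definition}\label{def:datum}
Let $f\colon X\to B$ be separated, with diagonal $\Delta$ and projections $p_1,p_2\colon X\times_BX\to X$. A \emph{duality datum} for $f$ is an invertible object $\omega\in\Dc(X)$ together with maps
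\[
\tr\colon f_!\omega\to\one_B,\qquad\cl\colon\Delta_*\one_X\to p_2^*\omega
\]
such that the following two composites are equivalences:
\begin{align*}
\alpha&\colon\one_X\simeq p_{1!}\Delta_*\one\xrightarrow{\cl}p_{1!}p_2^*\omega\simeq f^*f_!\omega\xrightarrow{\tr}\one_X,\\
\beta&\colon\omega\simeq p_{2!}(p_1^*\omega\otimes\Delta_*\one)\xrightarrow{\cl}p_{2!}(p_1^*\omega\otimes p_2^*\omega)\simeq f^*f_!\omega\otimes\omega\xrightarrow{\tr}\omega.
\end{align*}
\end{definition}

By a standard argument, recalled in Lemma~\ref{lem:criterion}, such an $f$ is admissible, with $f_\sharp=f_!(\omega\otimes-)$ and counit induced by $\tr$.

For the rest of this section, $\Dc$ is a proper formalism in which $\LL$ is invertible.

\subsection{The affine line}

The first lemma is a counterpart of the $\PP^1$-homotopy invariance discovered by Annala--Hoyois--Iwasa \cite[\S4]{AHI}. The proof is short because $h_c$ is functorial for automorphisms which do not extend to a given compactification.

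\begin{lemma}\label{lem:euler}
The restriction $e\colon\LL=h_c(\A^1)\to h_c(\{0\})=\one$ is zero.
\end{lemma}

\begin{proof}
Consider the automorphisms
\[
a(x,t)=(x+1,t),\qquad b(x,t)=(x,t+x)
\]
of $\A^1\times\PP^1$. Their commutator $bab^{-1}a^{-1}$ is $\id\times g$, where $g(t)=t+1$.

On $h_c(\A^1\times\PP^1)\simeq\LL\otimes h_c(\PP^1)$, the map $a$ acts through an automorphism of $\LL$. As $\LL$ is invertible, this is multiplication by an element of $\pi_0\map(\one,\one)$, and so it commutes with every morphism in the homotopy category. Hence the commutator acts as the identity. Cancelling $\LL$, we find that $g$ acts as the identity on $h_c(\PP^1)$. The same is then true of its conjugate $g'(t)=t/(1+t)$.

Since $g(0)=1=g'(\infty)$, the restrictions $h_c(\PP^1)\to\one$ to $0$ and to $\infty$ are homotopic. The second of these vanishes on $h_c(\A^1)$, and therefore so does the first.
\end{proof}

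\begin{lemma}\label{lem:class}
There is a map $c\colon s_*\LL\to\one$ in $\Dc(\A^1)$ such that $p_!(c)$ is an equivalence.
\end{lemma}

\begin{proof}
We use the deformation of $\A^1$ to the normal cone of the origin, namely
\[
\mu\colon W=\A^1_t\times\A^1_y\to\A^1_x,\qquad x=ty.
\]
Let $W_0=\{t=0\}$, and let $W^\circ$ be its complement. The map $\mu$ contracts $W_0\simeq\A^1$ to the origin. In the coordinates $(t,x)$, its restriction to $W^\circ$ is the projection $\Gm\times\A^1_x\to\A^1_x$. Applying $\mu_!$ to the localization sequence of $\one_W$ therefore gives a cofibre sequence
\[
\mu_!\one\to s_*\LL\xrightarrow{\ \partial\ }p^*h_c(\Gm)[1].
\]
Now apply $p_!$. The first map becomes the restriction $h_c(W)\to h_c(W_0)$. In the coordinates $(t,y)$ this is $e\otimes\LL$, which is zero by Lemma~\ref{lem:euler}. Thus
\[
p_!(\partial)\colon\LL\to p_!p^*h_c(\Gm)[1]\simeq\LL\otimes h_c(\Gm)[1]
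\]
has a retraction. Since $\LL$ is invertible, the retraction is of the form $\LL\otimes\rho\simeq p_!p^*(\rho)$ for some $\rho\colon h_c(\Gm)[1]\to\one$. The map $c:=p^*(\rho)\circ\partial$ has the required property.
\end{proof}

We fix such a map $c$, and write $c'\colon s_*\one\to\LL^{-1}$ for its twist by $\LL^{-1}$.

\begin{proposition}\label{prop:line}
The map $p\colon\A^1\to S$ has a duality datum with $\omega=\LL^{-1}$ in which $\tr$ is an equivalence.
\end{proposition}

\begin{proof}
Let $\tr$ be the equivalence $p_!\LL^{-1}\simeq\LL\otimes\LL^{-1}\simeq\one$. Let $d\colon\A^2\to\A^1$ be the difference of the two coordinates, and put
\[
\cl:=d^*(c')\colon\Delta_*\one\simeq d^*s_*\one\to\LL^{-1}.
\]
For $i=1,2$ the map $(p_i,d)\colon\A^2\to\A^1\times\A^1$ is an isomorphism, so that $p_{i!}d^*\simeq p^*p_!$ by base change. By Lemma~\ref{lem:class}, both $p_{1!}(\cl)$ and $p_{2!}(\cl)$ are equivalences. As $\omega$ is pulled back from $S$, every arrow in the composites $\alpha$ and $\beta$ is an equivalence.
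\end{proof}

\subsection{\'Etale morphisms}

A function $F\colon W\to\A^1$ with zero scheme $i\colon Z\to W$ gives a class
\[
c_F:=F^*(c')\colon i_*\one\to\LL^{-1}
\]
in $\Dc(W)$. We need to know how it depends on the equation.

\begin{lemma}\label{lem:unit}
If $G$ is an invertible function on $W$, then $c_{GF}$ and $c_F$ differ by an automorphism of $i_*\one$.
\end{lemma}

\begin{proof}
Given a closed subset $Z$ of a scheme, call $N\to C$ a \emph{$Z$-cover} if $N$ vanishes off $Z$ and the map $\map(N',N)\to\map(N',C)$ is an equivalence for every $N'$ which vanishes off $Z$. Any two $Z$-covers of $C$ are equivalent over $C$. If $g$ is admissible, then $g^*$ takes $Z$-covers to $g^{-1}(Z)$-covers. Indeed, by base change its left adjoint takes objects vanishing off $g^{-1}(Z)$ to objects vanishing off $Z$.

We claim that $c$ is a $\{0\}$-cover. By Proposition~\ref{prop:line} and Lemma~\ref{lem:criterion}, the functor $p_!$ has the fully faithful right adjoint $\LL^{-1}\otimes p^*(-)$, whose image contains $\one$. So for $N\in\Dc(S)$ the second map in
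\[
\map(s_*N,s_*\LL)\xrightarrow{\ c\ }\map(s_*N,\one)\xrightarrow{\ p_!\ }\map(N,\LL)
\]
is an equivalence. The composite is also an equivalence, because $s_*$ is fully faithful, $p_!s_*\simeq\id$, and $p_!(c)$ is invertible. This proves the claim. It follows that $c'$ is a $\{0\}$-cover as well.

The map $\Gm\to S$ is admissible, as it is the composite of an open immersion and $p$. Hence so is the projection $\mathrm{pr}\colon\Gm\times\A^1\to\A^1$. So is the multiplication $m\colon\Gm\times\A^1\to\A^1$, which differs from $\mathrm{pr}$ by an automorphism of the source. Thus $m^*(c')$ and $\mathrm{pr}^*(c')$ are both $(\Gm\times 0)$-covers of $\LL^{-1}$, and they differ by an equivalence of their sources. Pulling back along $(G,F)\colon W\to\Gm\times\A^1$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:etale}
Let $B\in\Sch_S$ be affine, let $F\in\Oc(B)[t]$, and let $W\subseteq\A^1_B$ be an open subscheme on which $dF/dt$ is invertible. Let $X\subseteq W$ be the zero scheme of $F$. Then the \'etale map $f\colon X\to B$ has a duality datum with $\omega=\one$.
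\end{proposition}

\begin{proof}
Write $q\colon W\to B$ for the projection and $i\colon X\to W$ for the inclusion. We define
\[
\tr_{W,F}\colon f_!\one\simeq q_!i_*\one\xrightarrow{q_!(c_F)}q_!\LL^{-1}\to p_!\LL^{-1}\simeq\one_B,
\]
where the second arrow is induced by the open immersion $W\subseteq\A^1_B$. This formula makes sense over any $B$ and commutes with base change. If $W'\subseteq W$ is open, then by naturality of $j_!j^*\to\id$, the restriction of $\tr_{W,F}$ along the open immersion $X\cap W'\subseteq X$ is $\tr_{W',F}$.

The diagonal of $f$ is open and closed, and we let $\cl$ be the counit $\Delta_*\one\simeq\Delta_!\one\to\one$. Each of $\alpha$ and $\beta$ is then obtained by pulling back $\tr_{W,F}$ along $X\to B$ and restricting to the diagonal, which is a section of $X\times_BX\to X$. So it suffices to prove the following over an arbitrary base $B$: if $\sigma\in\Oc(B)$ defines a section of $X\to B$, then the restriction of $\tr_{W,F}$ to the open subscheme $\sigma(B)\subseteq X$ is an equivalence.

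Write $F=(t-\sigma)G$. Then $G(\sigma)=(dF/dt)(\sigma)$ is a unit. Hence the open subscheme $W'\subseteq W$ on which $G$ is invertible satisfies $X\cap W'=\sigma(B)$, and the restriction in question is $\tr_{W',F}$. By Lemma~\ref{lem:unit}, it differs by an automorphism of $\one_B$ from
\[
\tr_{W',\,t-\sigma}=\tr_{\A^1_B,\,t-\sigma}.
\]
After translation by $\sigma$, the last map is the base change of $p_!(c')$ to $B$. This is an equivalence by Lemma~\ref{lem:class}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
Let $f\colon X\to B$ be smooth. There is a finite open cover $j_a\colon U_a\to X$ such that each $fj_a$ is a composite of open immersions, standard \'etale maps as in Proposition~\ref{prop:etale}, and base changes of $p$. By Propositions~\ref{prop:line} and~\ref{prop:etale}, each $fj_a$ is admissible.

By (L) we have Mayer--Vietoris sequences for extension by zero. So the objects $j_{a!}N$ generate $\Dc(X)$ under finite colimits. The left adjoint of $f^*$ is defined on $j_{a!}N$, with value $(fj_a)_\sharp N$, and hence it is defined everywhere. The base change and projection maps for $f_\sharp$ are equivalences on these generators, and hence on all objects. This proves (1).

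The counit $p_\sharp p^*\to\id$ is induced by $\tr$, which is an equivalence. This gives (2). For (3), we have $p_\sharp s_*\simeq p_!(\LL^{-1}\otimes s_*(-))\simeq\LL^{-1}\otimes-$.

Finally, let $\Phi\colon\Dc\to\Dc'$ be a morphism of proper formalisms. It preserves $\LL$, so that the above applies to $\Dc'$. The exchange map $f_\sharp\Phi\to\Phi f_\sharp$ is an equivalence for open immersions, and by Lemma~\ref{lem:criterion} for maps with a duality datum. Hence it is an equivalence for the composites $fj_a$. Checking on the generators $j_{a!}N$, we see that it is one for $f$.
\end{proof}

\section{Construction of the universal proper formalism}

\begin{construction}\label{cons:universal}
Let $B\in\Sch_S$. Equip $\Fun(\Prop_B,\Sp)$ with the Day convolution product, so that the Yoneda functor $X\mapsto\Sigma^\infty_+\Hom_B(X,-)$ takes fibre products over $B$ to tensor products. Let $\Cc^\eff(B)$ be its quotient by the localizing subcategory generated by the image of $\emptyset$ and the total cofibres of the images of abstract blowup squares. This subcategory is a tensor ideal, as such squares are stable under products. We obtain a symmetric monoidal excisive functor
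\[
y\colon\Prop_B^\op\to\Cc^\eff(B).
\]
Colimit-preserving functors from $\Cc^\eff(B)$ to a presentable stable $\infty$-category are the same as excisive functors on $\Prop_B^\op$, and likewise for symmetric monoidal functors. We put
\[
\LL:=\fib\big(y(\PP^1_B)\to y(\infty)\big),\qquad\Cc(B):=\Cc^\eff(B)[\LL^{-1}].
\]
Base change of schemes makes $\Cc^\eff$ and $\Cc$ into functors $\Sch_S^\op\to\CAlg(\mathrm{Pr}^{\mathrm L}_{\mathrm{st}})$.
\end{construction}

\begin{lemma}\label{lem:P}
The functor $\Cc^\eff$ satisfies \textup{(P)}. For proper $f$, the functor $f_*$ preserves colimits and $f_*y(X)\simeq y(X)$.
\end{lemma}

\begin{proof}
Let $f\colon B'\to B$ be proper. The forgetful functor $\Prop_{B'}\to\Prop_B$ is left adjoint to base change, so on opposite categories it is right adjoint. Both functors preserve $\emptyset$ and abstract blowup squares. They therefore extend to an adjunction $f^*\dashv f_*$ between colimit-preserving functors. The base change and projection maps can be tested on the generators $y(X)$. There they are given by the isomorphisms $X\times_BY\simeq X\times_{B'}(B'\times_BY)$.
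\end{proof}

\begin{lemma}\label{lem:fractions}
Let $U\subseteq B$ be open. Composition with the restriction $r\colon\Prop_B\to\Prop_U$ identifies excisive functors on $\Prop_U^\op$ with those excisive functors on $\Prop_B^\op$ which vanish on every $Y$ with $Y_U=\emptyset$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the class of maps which are isomorphisms over $U$. We first check that $r$ is the $\infty$-categorical localization at $\mathcal W$. This class is closed under composition and base change. By the calculus of fractions \cite[\S7.2]{Cisinski}, the mapping spaces of the localization are the filtered colimits
\[
\varinjlim_{(X'\to X)\in\mathcal W}\Hom_B(X',Y).
\]
Such a colimit is a set, and it maps bijectively to $\Hom_U(X_U,Y_U)$. Surjectivity follows by taking the schematic closure of a graph, and injectivity by taking an equalizer. Moreover, $r$ is essentially surjective. Indeed, by Nagata's theorem any $Y\in\Prop_U$ is a dense open subscheme of some $\overline Y\in\Prop_B$. It is also closed in $\overline Y_U$, and hence equal to it.

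Let $Z$ be a closed complement of $U$, and let $H$ be an excisive functor on $\Prop_B^\op$ with the stated vanishing. A map $X'\to X$ in $\mathcal W$ is part of an abstract blowup square with centre $X_Z$. So $H$ inverts $\mathcal W$ and descends to a functor $H_U$ on $\Prop_U^\op$.

To see that $H_U$ is excisive, take an abstract blowup $X'\to X$ over $U$ with centre $C$. By the above it extends to a map $\overline X{}'\to\overline X$ in $\Prop_B$. This map is an isomorphism away from the union of $\overline X_Z$ and the schematic closure of $C$. Thus every abstract blowup square over $U$ is the restriction of one over $B$, and $H_U$ is excisive. Conversely, it is clear that the composite of $r$ with an excisive functor is excisive and has the stated vanishing.
\end{proof}

\begin{proposition}\label{prop:universal}
Both $\Cc^\eff$ and $\Cc$ are proper formalisms in which proper pushforwards preserve colimits. In $\Cc$, the object $h_c(\A^1)$ is invertible.
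\end{proposition}

\begin{proof}
We begin with $\Cc^\eff$, for which (P) is Lemma~\ref{lem:P}. The category $\Cc^\eff(\emptyset)$ vanishes because its unit does.

Let $i\colon Z\to B$ be a closed immersion with complement $j\colon U\to B$. As $Z\times_BZ=Z$, the algebra $y(Z)\simeq i_*\one$ is idempotent. If $Y_U=\emptyset$, then $\emptyset\to Y$ is an abstract blowup with centre $Y_Z$, so that $y(Y)\simeq y(Y)\otimes y(Z)$. It follows that the objects $y(Y)$ with $Y_U=\emptyset$ generate exactly the localizing subcategory of $y(Z)$-modules. By Lemma~\ref{lem:fractions}, the functor $j^*$ is the quotient by this subcategory.

Let $I:=\fib(\one\to y(Z))$. In the cofibre sequence
\[
I\otimes N\to N\to y(Z)\otimes N,
\]
the last term is a $y(Z)$-module, and the first is left orthogonal to all $y(Z)$-modules. Hence $j^*$ has a fully faithful left adjoint $j_!$, and the counit $j_!j^*N\to N$ is the first map above. By the projection formula for $i_*$, the last term is $i_*i^*N$. This proves (L). Since $j^*$ is essentially surjective and $I$ is compatible with base change, the formula $j_!j^*\simeq I\otimes-$ also gives (O).

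For any $B'\to B$ we have $\Cc(B')\simeq\Cc^\eff(B')\otimes_{\Cc^\eff(B)}\Cc(B)$. The adjunctions $f^*\dashv f_*$ and $j_!\dashv j^*$ consist of colimit-preserving functors, which are linear over the base by the projection formulas. So they are preserved by this extension of scalars, together with the exchange equivalences and the localization sequences. Thus $\Cc$ is a proper formalism too. Finally, localization on $\PP^1$ gives $h_c(\A^1)\simeq\LL$, which is invertible in $\Cc(S)$ by construction.
\end{proof}

\section{Comparison with motivic spectra}

\begin{recollection}[Coefficient systems]\label{rec:cosy}
A presentable \emph{coefficient system} is a functor $\Sch_S^\op\to\CAlg(\mathrm{Pr}^{\mathrm L}_{\mathrm{st}})$ which satisfies properties (1)--(3) of Theorem~\ref{thm:duality} and the axiom (L), and in which $i_*$ is fully faithful for closed immersions $i$. A morphism of coefficient systems is a natural transformation which commutes with $f_\sharp$ for smooth $f$. We use two known theorems.
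\begin{enumerate}
\item[(a)] The functor $\SH$ is the initial coefficient system \cite[\S7]{DG}.
\item[(b)] The functor $\SH$ is a proper formalism in which proper pushforwards preserve colimits and $h_c(\A^1)\simeq\T^{-1}$. A morphism between coefficient systems in which proper pushforwards preserve colimits commutes with proper pushforwards. See \cite{Ayoub} and \cite[Theorem~2.4.50, Proposition~2.4.53]{CD}.
\end{enumerate}
\end{recollection}

\begin{construction}\label{cons:phi}
Let $\Dc$ be a proper formalism. For proper $\pi\colon X\to B$, put $h_\Dc(X):=\pi_*\one\in\CAlg(\Dc(B))$. This is functorial in the arrow $\pi$. Indeed, in the cocartesian fibration over $\Sch_S^\op$ classified by $\CAlg(\Dc(-))$, it is obtained from the unit section by taking cartesian lifts.

By (P), the resulting functors $h_\Dc\colon\Prop_B^\op\to\CAlg(\Dc(B))$ are natural in $B$ and preserve finite coproducts. They therefore define symmetric monoidal functors to $\Dc(B)$, naturally in $B$. These functors are excisive. To see this for the square \eqref{eq:square}, we may take $B=X$ and restrict to $Z$ and to $X-Z$, where the claim follows from base change.

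Taking $\Dc=\SH$, the universal property of Construction~\ref{cons:universal} gives a natural transformation
\[
\Phi\colon\Cc\to\SH,\qquad\Phi(y(X))=h(X).
\]
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The category $\Cc(S)$ has the stated universal property by construction. So we must show that $\Phi_S$ is an equivalence.

By Proposition~\ref{prop:universal} and Theorem~\ref{thm:duality}, the functor $\Cc$ is a coefficient system. By Recollection~\ref{rec:cosy}(a) there is a morphism of coefficient systems $\Psi\colon\SH\to\Cc$.

For proper $f$, the exchange map $\Phi f_*\to f_*\Phi$ is an equivalence on the generators $y(X)\otimes\LL^{\otimes n}$, by Lemma~\ref{lem:P} and the projection formula. Both sides preserve colimits, so $\Phi$ is a morphism of proper formalisms. By the last part of Theorem~\ref{thm:duality}, it is a morphism of coefficient systems. Hence $\Phi\Psi$ is an endomorphism of the initial object, and $\Phi\Psi\simeq\id$.

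By Recollection~\ref{rec:cosy}(b), the morphism $\Psi$ commutes with proper pushforwards. We obtain equivalences
\[
\Psi_S\Phi_S\circ y\simeq\Psi_S\circ h_\SH\simeq h_\Cc\simeq y
\]
of functors $\Prop_S^\op\to\CAlg(\Cc(S))$, the last one by Lemma~\ref{lem:P}. The universal property of $\Cc(S)$ now gives $\Psi_S\Phi_S\simeq\id$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dual}]
Let $\mathcal A$ be the universal small, stable, idempotent complete symmetric monoidal $\infty$-category with a symmetric monoidal excisive functor from $\Prop_S^\op$ for which $\LL$ is invertible. Comparing universal properties gives $\Ind(\mathcal A)\simeq\Cc(S)$. So $\mathcal A\simeq\SH_S^\omega$ by Theorem~\ref{thm:main}.

Passing to opposites, $\mathcal A^\op$ is universal among such categories with a symmetric monoidal functor from $\Prop_S$ which kills $\emptyset$, takes abstract blowup squares to pushouts, and inverts the cofibre $\T$ of $\infty\to\PP^1$. Hence $\Ind(\mathcal A^\op)\simeq\Pc_S[\T^{-1}]$.
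\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bittner}]
Proposition~\ref{prop:hironaka} and Corollary~\ref{cor:dual} give symmetric monoidal equivalences
\[
\Mc_k\simeq\Pc_k[\T^{-1}]\simeq\Ind\big((\SH_k^\omega)^\op\big).
\]
They take a smooth projective $X$ to $h(X)$, which is the dual of the dualizable object $\Sigma^\infty_\T X_+$. The Tate twists of these objects therefore generate $\SH_k^\omega$ as a thick subcategory, and all compact objects are dualizable. So duality is a symmetric monoidal equivalence $(\SH_k^\omega)^\op\simeq\SH_k^\omega$. The composite equivalence $\Mc_k\simeq\SH_k$ extends $X\mapsto h(X)^\vee\simeq\Sigma^\infty_\T X_+$.
\end{proof}

\section{Resolvable motives from smooth projective schemes}

We now prove Theorem~\ref{thm:resolvable}. Smooth projective schemes are not closed under intersections, so there is no proper formalism to appeal to. We prove Atiyah duality directly, using the orientation. This section is independent of the previous three.

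\begin{notation}
Let $S$ be affine and let $E\in\CAlg(\SH_S)$ be oriented. Smooth blowup squares become pushouts in $\SH_S$, so there is a symmetric monoidal left adjoint $\Mc_S\to\SH_S$. By definition, $E'$ is the image of $E$ under its right adjoint. We obtain a symmetric monoidal left adjoint
\[
R\colon\Mod_{E'}(\Mc_S)\to\Mod_E(\SH_S),
\]
and we write $\M(X)$ for the free $E'$-module on $X\in\SmProj_S$.
\end{notation}

The right adjoint of $R$ takes the unit to the unit, so that $\map(N,\one)\simeq\map(RN,\one)$ for all $N$. It follows that
\begin{equation}\label{eq:ff}
\map(N,N')\xrightarrow{\ \simeq\ }\map(RN,RN')\qquad\text{whenever $N'$ is dualizable.}
\end{equation}
In particular, a class $u\in E^{2n,n}(X)$ is a map $\M(X)\to\one(n)$. Together with the diagonal of $X$, it defines a cap product $\cap u\colon\M(X)\to\M(X)(n)$.

\begin{recollection}[Gysin maps]\label{rec:gysin}
We use the following facts about $\Mod_E(\SH_S)$; see \cite{Deglise}. A closed immersion $Z\subseteq X$ of codimension $r$ between smooth schemes has a purity equivalence from the motive of $X/(X-Z)$ to the $r$-th twist of the motive of $Z$. It is compatible with transverse base change, and for the zero section of a vector bundle it is the cap product with the Thom class. It defines the Gysin map of the immersion and the class $[Z]\in E^{2r,r}(X)$. Gysin maps extend functorially to projective morphisms between smooth schemes, compatibly with products. The Gysin map of $Y\to S$ is called the fundamental class of $Y$.
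\end{recollection}

\begin{lemma}\label{lem:Pn}
The object $\M(\PP^n)$ is dualizable.
\end{lemma}

\begin{proof}
This is clear for $n\le1$, and we argue by induction. If three corners of a blowup square are dualizable, then so is the fourth.

Choose a point $a\in\PP^n(S)$ and a disjoint linear subspace $\Lambda\simeq\PP^{n-2}$, and let $V$ be the blowup of $\PP^n$ along $a\sqcup\Lambda$. The projections from $a$ and from $\Lambda$ exhibit $V$ as the blowup of $\PP^{n-1}\times\PP^1$ along $\PP^{n-2}\times\{\infty\}$. The exceptional divisor of this second blowup is the blowup of $\PP^{n-1}$ at a point, whose motive is dualizable by induction. So $\M(V)$ is dualizable. The exceptional divisor of $V\to\PP^n$ is $\PP^{n-1}\sqcup(\PP^{n-2}\times\PP^1)$, and the claim follows.
\end{proof}

The next lemma lifts Gysin maps along $R$. Its use of the deformation space over $\PP^1$ follows Tang \cite{Tang}, whose Gysin maps underlie the Atiyah duality theorem of \cite{AHI2}. Those works use Zariski descent, which is not available here.

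\begin{lemma}\label{lem:gysin}
Let $i\colon Z\to X$ be a closed immersion of codimension $r$ in $\SmProj_S$. There is a map $\gamma\colon\M(X)\to\M(Z)(r)$ such that
\begin{enumerate}
\item the composite $i\circ\gamma\colon\M(X)\to\M(X)(r)$ is the cap product with $[Z]$;
\item $R(\gamma)$ is the Gysin map.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the blowup of $X\times\PP^1$ along $Z\times0$. Let $P\subseteq D$ be the exceptional divisor, which is the projective completion of the normal bundle of $Z$. Let $B\subseteq D$ be the strict transform of $X\times0$, which is the blowup of $X$ along $Z$, with exceptional divisor $P\cap B$. The strict transform of $Z\times\PP^1$ is isomorphic to $Z\times\PP^1$. It is disjoint from $B$, and it meets $P$ transversally in the zero section. Put
\[
\mathrm{Th}:=\M(P)/\M(P\cap B),\qquad Q:=\M(D)/\M(B).
\]
The two blowup squares give equivalences
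\[
\M(D)/\M(P)\simeq\M(X\times\PP^1)/\M(Z\times0),\qquad\M(B)/\M(P\cap B)\simeq\M(X\times0)/\M(Z\times0),
\]
and hence a cofibre sequence
\[
\mathrm{Th}\xrightarrow{\ \iota_0\ }Q\to\M(X)\otimes\big(\M(\PP^1)/\M(0)\big).
\]
Let $\iota_\infty\colon\M(X)\to Q$ be the inclusion of the fibre at $\infty$. Its image in the third term is obtained from $\infty\colon\one\to\M(\PP^1)/\M(0)\simeq\one(1)$ by tensoring with $\M(X)$. The map $\infty$ vanishes after applying $R$, so it vanishes by \eqref{eq:ff}. Therefore $\iota_\infty\simeq\iota_0\circ\sigma$ for some $\sigma\colon\M(X)\to\mathrm{Th}$.

Since $B$ misses $Z\times\PP^1$, purity for $Z\times\PP^1\subseteq D$ followed by the projection to $Z$ defines a map $g\colon RQ\to R\M(Z)(r)$. By \eqref{eq:ff}, its composite with $R\M(Z)(r)\to\one(r)$ comes from a map $\tau\colon Q\to\one(r)$. The maps of pairs $(P,P\cap B)\to(D\times Z,B\times Z)$ and $(D,B)\to(D\times X,B\times X)$ induce
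\[
\theta\colon\mathrm{Th}\to Q\otimes\M(Z)\xrightarrow{\ \tau\ }\M(Z)(r),\qquad\kappa\colon Q\to Q\otimes\M(X)\xrightarrow{\ \tau\ }\M(X)(r),
\]
and $i\circ\theta\simeq\kappa\circ\iota_0$ by construction. We define $\gamma:=\theta\circ\sigma$.

We have $i\circ\gamma\simeq\kappa\circ\iota_\infty$, which is the cap product with $\tau\circ\iota_\infty=[Z]$. This proves (1). By transverse base change, $g\circ R(\iota_0)$ is the purity map for the zero section of $P$. This is the cap product with the Thom class $\tau\circ\iota_0$, and so it equals $R(\theta)$. Thus $R(\gamma)\simeq g\circ R(\iota_\infty)$. By transverse base change again, this is the Gysin map of $i$.
\end{proof}

\begin{proposition}\label{prop:atiyah}
For every $Y\in\SmProj_S$, the object $\M(Y)$ is dualizable.
\end{proposition}

\begin{proof}
Blowing up a component shows that $\M$ takes disjoint unions to sums. So we may assume that $Y$ has constant relative dimension $d$. Choose an embedding $Y\subseteq\PP^n$. By Lemma~\ref{lem:Pn} and \eqref{eq:ff}, the fundamental class of $\PP^n$ lifts to a map $\one(n)\to\M(\PP^n)$. Composing it with the map of Lemma~\ref{lem:gysin} and twisting, we obtain
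\[
\eta\colon\one(d)\to\M(Y)
\]
such that $R(\eta)$ is the fundamental class of $Y$.

Let $\delta\colon\M(Y)\otimes\M(Y)\to\one(d)$ be the class of the diagonal $\Delta$. For $a=1,2$ consider
\[
\varphi_a\colon\M(Y)(d)\xrightarrow{\id\otimes\eta}\M(Y\times Y)\xrightarrow{\cap\delta}\M(Y\times Y)(d)\xrightarrow{p_a}\M(Y)(d).
\]
By Lemma~\ref{lem:gysin}(1), the map $\cap\delta$ factors through $\Delta$. Since $p_1\Delta=p_2\Delta$, we conclude that $\varphi_1\simeq\varphi_2$.

The map $\varphi_1$ is the cap product with $\delta\circ(\id\otimes\eta)\in E^{0,0}(Y)$. By \eqref{eq:ff}, this class can be computed after applying $R$, where it is $p_{1*}\Delta_*(1)=1$. So $\varphi_1$ is the identity. On the other hand, $\varphi_2$ is the composite
\[
\M(Y)(d)\xrightarrow{\id\otimes\Delta\eta}\M(Y)\otimes\M(Y)\otimes\M(Y)\xrightarrow{\delta\otimes\id}\M(Y)(d).
\]
The pairing $\delta$ gives a map from $\M(Y)(-d)$ to the internal dual $\M(Y)^\vee$, so $\Delta\eta$ gives a map $\one\to\M(Y)^\vee\otimes\M(Y)$. The equality $\varphi_2\simeq\id$ says that this map lifts the identity along $\M(Y)^\vee\otimes\M(Y)\to\underline{\Hom}(\M(Y),\M(Y))$. The existence of such a lift is equivalent to dualizability.
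\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resolvable}]
The objects $\M(Y)(n)$ are compact generators of $\Mod_{E'}(\Mc_S)$, and their images under $R$ are compact. By Proposition~\ref{prop:atiyah} and \eqref{eq:ff}, the functor $R$ is fully faithful on them. Hence it is fully faithful. It identifies the compact objects with the thick subcategory generated by the $R\M(Y)(n)$. For $E=\kgl$ over an affine Dedekind scheme, this is $\DM^\kgl_{S,\res}$.
\end{proof}

\section{Further topics}

\subsection{Examples}

\begin{example}[Weil cohomology theories]
Let $H\colon\Prop_S^\op\to\Ec$ be as in Theorem~\ref{thm:main}(2). Then $H(X)$ is dualizable for every smooth proper $X$, because $h(X)$ is. Suppose in addition that $\Ec$ is $\mathbf Q$-linear and that the symmetry of the tensor square of the reduced $H(\PP^1)$ is the identity. Then the functor $\SH_S\to\Ec$ factors uniquely through the plus part of the rationalization of $\SH_S$, which is the category of Beilinson motives \cite[Theorem~16.2.13]{CD}. So $H$ receives regulator maps from rational motivic cohomology. For theories defined at the level of complexes, finite-dimensionality, duality and cycle classes are thus consequences of the K\"unneth formula, excision and the cohomology of $\PP^1$.
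\end{example}

\begin{example}[Compact supports]
Let $F\in\Pc_S[\T^{-1}]$. For separated $f\colon U\to S$ with a compactification $\overline U$, put $F_c(U):=\fib(F(\overline U)\to F(\overline U-U))$. By Corollary~\ref{cor:dual}, this is the value of an exact functor on $f_!\one\in\SH_S^\omega$. Hence $F_c$ is covariant for all \'etale maps, and it takes Nisnevich squares to pushouts.
\end{example}

\begin{example}[Invertibility is needed]
\'Etale sheaves of $\mathbf F_p$-vector spaces form a proper formalism over $\mathbf F_p$. The Artin--Schreier sequence shows that $\LL=0$ in this formalism, and that $\A^1$-invariance fails.
\end{example}

\subsection{Open problems}

\begin{question}[Smooth projective schemes at the characteristic]
\emph{Is $\Mc_S\to\SH_S$ fully faithful for every affine Dedekind scheme $S$?} Theorem~\ref{thm:bittner} settles fields of characteristic zero, and Theorem~\ref{thm:resolvable} is the analogue for modules over an oriented ring.
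\end{question}

\appendix

\section{A criterion for duality}

The following lemma is a form of the criterion for cohomological smoothness in \cite{Zavyalov} and \cite[Lecture~V]{Scholze}. We include the argument in the form used above.

\begin{lemma}\label{lem:criterion}
Let $(\omega,\tr,\cl)$ be a duality datum for $f\colon X\to B$ in a proper formalism $\Dc$. Then $f$ is admissible, with $f_\sharp=f_!(\omega\otimes-)$ and counit induced by $\tr$. Every morphism of proper formalisms out of $\Dc$ commutes with $f_\sharp$.
\end{lemma}

\begin{proof}
Put $F:=f_!(\omega\otimes-)$. We have natural transformations
\begin{align*}
\varepsilon&\colon Ff^*N\simeq f_!\omega\otimes N\xrightarrow{\tr}N,\\
\eta&\colon M\simeq p_{1!}(\Delta_*\one\otimes p_2^*M)\xrightarrow{\cl}p_{1!}p_2^*(\omega\otimes M)\simeq f^*FM.
\end{align*}
Under base change and the projection formula, the two triangle composites become $\alpha\otimes f^*N$ and $f_!(\beta\otimes M)$, so they are equivalences. The transformations $\eta$ and $\varepsilon$ induce maps in both directions between $\map(FM,N)$ and $\map(M,f^*N)$. By naturality, the two composites of these maps are given by composition with the triangle composites. So both maps are equivalences, and $\varepsilon$ is the counit of an adjunction $F\dashv f^*$.

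Base change, tensoring with an object of $\Dc(B)$, and morphisms of proper formalisms each commute with $F$ and with $f^*$, compatibly with $\varepsilon$ and $\eta$ (Recollection~\ref{rec:shriek}). In each case the triangle composites remain equivalences, and the counit is taken to the counit. The exchange map for $f_\sharp$ is therefore the given commutation equivalence for $F$.
\end{proof}

\section{Smooth and abstract blowups in characteristic zero}

The next result is essentially contained in \cite{GN} and \cite{Kuijper1}. We give a proof for smooth projective varieties.

\begin{proposition}\label{prop:hironaka}
If $k$ is a field of characteristic zero, then the inclusion $u\colon\SmProj_k\to\Prop_k$ induces a symmetric monoidal equivalence $\Pc_k^\sm\simeq\Pc_k$.
\end{proposition}

\begin{proof}
The induced functor is $\lambda u_!$, where $u_!$ is left Kan extension and $\lambda$ is the localization onto excisive presheaves. It is symmetric monoidal because $u$ preserves finite products. Its right adjoint is the restriction $u^*$, which is conservative by Chow's lemma, resolution of singularities and induction on the dimension. It remains to show that the unit is an equivalence.

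For an integral $X\in\Prop_k$ and a presheaf $G$, let $G^{\mathrm{gen}}(X)$ be the filtered colimit of the spectra $G(X')$ over all proper birational maps $X'\to X$ with $X'$ integral. The functor $G\mapsto G^{\mathrm{gen}}(X)$ preserves colimits, and it takes the presheaf represented by $Y$ to $\Sigma^\infty_+Y(k(X))$. On points with values in a field, an abstract blowup square is a pushout of sets along an injection. Hence this functor inverts $G\to\lambda G$.

Let $F\in\Pc_k^\sm$, and let $K$ be the fibre of $u_!F\to\lambda u_!F$. Since $u^*u_!\simeq\id$, the presheaf $u^*K$ is the fibre of the unit, and so it lies in $\Pc_k^\sm$. We show that $K(X)=0$ for connected $X\in\SmProj_k$, by induction on the dimension. As $K^{\mathrm{gen}}(X)=0$, any class in $\pi_*K(X)$ vanishes on some proper birational $X'\to X$. By Hironaka's theorem, $X'$ is dominated by a sequence of blowups of $X$ in smooth nowhere dense centres. By the inductive hypothesis, each of these blowups induces an equivalence on $K$. So the class is zero.
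\end{proof}

\end{document}
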